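\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title[Free pressure of tensor GUE models]
{Oscillation of free pressure and failure of large deviations
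for tensor GUE models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For independent GUE matrices acting on overlapping tensor factors, the free
pressure need not converge, the limsup and liminf versions of microstate
entropy differ, and the large deviation principle fails. The last failure
occurs even for the eigenvalue distribution of one linear pencil.
\end{abstract}

\maketitle

\section*{Introduction}

Voiculescu's microstate free entropy \cite{V1} is defined by a limsup over
the size of matrices, and it has been asked ever since whether a liminf would
give the same value (see \cite{V2}). In probabilistic terms, one asks whether
the joint distribution of several GUE matrices satisfies a large deviation
principle. This is true for one matrix \cite{BG}. For several matrices there
are upper and lower bounds \cite{BCG} and a large deviation principle along
each ultrafilter \cite{J2}. The free pressure in the sense of F.~Hiai
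\cite{Hi} is known to converge for small potentials \cite{GM} and for suitable
convex ones \cite{Da,J1}. The general question is still open; see \cite{GHR}.

The same question arises for the {\it tensor GUE models}, in which independent
GUE matrices act on prescribed factors, or legs, of a tensor product. These
are the standard matrix models for graph products \cite{CC}, and they describe
quantum spin systems with random local interactions \cite{ML}. Their typical
behavior is understood up to strong convergence \cite{MT,CGH}, but to our
knowledge their large deviations have not been determined. The purpose of this
paper is to answer the question for these models, in the negative. The failure
occurs in the simplest overlapping arrangement, where matrices
$G_i\otimes1$ and $1\otimes G_j$ act on $\bC^n\otimes\bC^n\otimes\bC^n$ and
the $G_i$ are independent GUE matrices on $\bC^n\otimes\bC^n$. This family is
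asymptotically free and semicircular, just like an ordinary GUE family. We do
not settle Voiculescu's original problem, in which all matrices act on the
same legs.

The closest earlier result is the theorem of V.~Alekseev and A.~Thom \cite{AT}
that the first order theory of the tracial matrix algebras does not converge
(see also \cite{AG}). Like them, we use the internality theorem of Alekseev,
Liu and Thom \cite{ALT} to make an arithmetic property of $n$ visible in
approximate identities. A first order sentence, however, may contain both
existential and universal quantifiers, while a pressure contains none. Indeed,
the existence of microstates does not depend on $n$ once $n$ is large. The new
point is that, for overlapping legs, volume can do the work of a universal
quantifier.

Section 1 collects the results that we quote. In Section 2 we define the upper
and lower pressures and entropies of the model and relate them by a
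variational principle. In Section 3 we show that the pentagon equation,
together with one relation involving the flip of $\bC^n\otimes\bC^n$, has
approximate selfadjoint unitary solutions only if $n$ is close in ratio to a
power of $2$. The flip is not among our variables, and in Section 4 we show
how to recognize it. In Section 5 we construct a polynomial whose pressure is
strictly larger along $n=2^j$ than along $n=3\cdot2^j$, and we deduce that the
upper and lower entropies can differ by an arbitrarily large amount. Finally,
in Section 6 we remove the norm cutoff and obtain a Gaussian matrix, linear in
the $G_i$ with fixed matrix coefficients, whose eigenvalue distribution
satisfies no large deviation principle at the natural speed $n^4$.

\section{Preliminaries}

Let $M_n$ be the algebra of complex $n\times n$ matrices. On every matrix
algebra, $\tr$ denotes the normalized trace, $\|\cdot\|$ the operator norm and
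$\|A\|_2:=\tr(A^*A)^{1/2}$. A {\it symmetry} is a selfadjoint unitary. For
selfadjoint $A$, the symmetry $\mathrm{sgn}(A)$ (with $\mathrm{sgn}(0):=1$)
satisfies
\begin{equation}\label{F-1.1}
\|A-\mathrm{sgn}(A)\|_2\le\|A^2-1\|_2 .
\end{equation}
The flip $F\in M_n\otimes M_n$ is given by $F(\xi\otimes\eta)=\eta\otimes\xi$.
For $W\in M_n\otimes M_n$ we write $W_{12},W_{13},W_{23}$ for its copies on
the indicated legs of $M_n^{\otimes3}$. The trace-preserving conditional
expectations onto sets of legs are denoted by $E_1,E_{23}$, and so on.
Integrals over a unitary group are taken with respect to the Haar probability
measure. If $\Theta$ is a linear map from $(M_m,\|\cdot\|_2)$ to a Hilbert
space, then Schur orthogonality gives
\begin{equation}\label{F-1.2}
\int_{U(m)}\|\Theta(U)\|^2\,dU=m^{-2}\|\Theta\|_{\rm HS}^2,
\end{equation}
where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

Let $\omega$ be a free ultrafilter on $\bN$. The tracial ultraproduct
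$\prod_\omega M_{d_k}$ consists of the norm-bounded sequences modulo those
with $\lim_\omega\|x_k\|_2=0$. Unital $*$-subalgebras $B_k\subset M_{d_k}$
define a von Neumann subalgebra $\prod_\omega B_k$. We use the following four
results.

\begin{itemize}
\item[(I)] (Internality \cite[Theorem B]{ALT}.) Let $u_1,\dots,u_p$ be
unitaries in $\cM=\prod_\omega M_{d_k}$ and let $\cB$ be their commutant in
$\cM$. Assume that they have spectral gap, that is, for some $\kappa>0$,
$$
\sum_{i=1}^p\|[u_i,x]\|_2^2\ge\kappa\|x-E_\cB(x)\|_2^2
\quad\mbox{for all $x\in\cM$}.
$$
Then $\cB=\prod_\omega B_k$ for some unital $*$-subalgebras
$B_k\subset M_{d_k}$.
\item[(II)] (Quantum expanders \cite{Has}.) There are $p\in\bN$ and
$\kappa_0>0$ such that, for every large $n$, some $u_1,\dots,u_p\in U(n)$
satisfy $\sum_i\|[u_i,x]\|_2^2\ge\kappa_0\|x-\tr(x)1\|_2^2$ for all
$x\in M_n$.
\item[(III)] (Orthogonalization \cite{dlS}.) If $a_1,\dots,a_m\in M_n$ are
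positive, $\sum_ia_i=1$ and $\sum_i\tr(a_i^2)>1-\delta$, then there are
projections $p_1,\dots,p_m\in M_n$ with $\sum_ip_i=1$ and
$\sum_i\|a_i-p_i\|_2^2\le9\delta$.
\item[(IV)] (The little Grothendieck inequality of Pisier and Haagerup
\cite{Ha}.) If $\Theta$ is a linear map of norm $\delta$ from
$(M_n,\|\cdot\|)$ to a Hilbert space, then for every finite family
$a_i\in M_n$,
$$
\sum_i\|\Theta(a_i)\|^2\le\delta^2\Bigl(\Big\|\sum_ia_i^*a_i\Big\|
+\Big\|\sum_ia_ia_i^*\Big\|\Bigr).
$$
\end{itemize}

We also need an elementary fact.

\begin{itemize}
\item[(V)] Let $C_k\subset M_{d_k}$ be unital abelian $*$-subalgebras, with
minimal projections $q_i$ (depending on $k$). If $x=(x_k)$ commutes with
$\prod_\omega C_k$, then $x$ is also represented by $(\sum_iq_ix_kq_i)$.
\end{itemize}

\noindent
Indeed, $\sum_iq_ix_kq_i$ is the average of $ux_ku^*$ over the unitaries
$u\in C_k$, and $\max_u\|[u,x_k]\|_2\to0$ along $\omega$ because maximizing
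unitaries define an element of $\prod_\omega C_k$. It follows from (V) that if
$C_k$ is maximal abelian in $B_k$, then $\prod_\omega C_k$ is maximal abelian
in $\prod_\omega B_k$.

\section{Free pressure and entropy for overlapping legs}

Let $\cH_n$ be the space of selfadjoint elements of $M_n\otimes M_n$. With the
norm $\|\cdot\|_2$ it is a Euclidean space of dimension $n^4$. We normalize
its Lebesgue measure $\lambda_n$ so that
$$
d\gamma_n(A):=\exp\bigl(-\tfrac12n^4\|A\|_2^2\bigr)\,d\lambda_n(A)
$$
is a probability measure. Then $\gamma_n$ is the law of a GUE matrix of size
$n^2$. Put $\cH_{n,R}:=\{A\in\cH_n:\|A\|\le R\}$. Since
$\lambda_n(\cH_{n,3})\ge\gamma_n(\cH_{n,3})\to1$, for large $n$ we have
\begin{equation}\label{F-2.1}
(R/4)^{n^4}\le\lambda_n(\cH_{n,R})\le e^{R^2n^4/2}
\quad\mbox{for all $R>0$}.
\end{equation}

Fix $N=N_1+N_2$. For $A=(A_1,\dots,A_N)\in\cH_n^N$ define an $N$-tuple in
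$M_n^{\otimes3}$ by
$$
\widehat A:=(A_1\otimes1,\dots,A_{N_1}\otimes1,\,
1\otimes A_{N_1+1},\dots,1\otimes A_N).
$$
We call the first $N_1$ variables {\it left} variables and the others
{\it right} variables. Let $\cT_R$ be the weakly* compact set of tracial
states on the $N$-fold unital full free product of $C([-R,R])$. Each
$A\in\cH_{n,R}^N$ determines $\mu_A\in\cT_R$ by
$\mu_A(h):=\tr(h(\widehat A))$ for noncommutative polynomials $h$.

\begin{definition}\label{D-2.1}
For a selfadjoint noncommutative polynomial $h$ in $N$ selfadjoint variables,
set
$$
P_{R,n}(h):=\frac1{n^4}\log\int_{\cH_{n,R}^N}
\exp\bigl(-n^4\tr(h(\widehat A))\bigr)\,d\lambda_n^{\otimes N}(A).
$$
The {\it upper} and {\it lower free pressures} $\overline\pi_R(h)$ and
$\underline\pi_R(h)$ are the limsup and the liminf of $P_{R,n}(h)$ as
$n\to\infty$. The {\it upper entropy} of $\mu\in\cT_R$ is
$$
\overline\chi_R(\mu):=\inf_O\,\limsup_{n\to\infty}\frac1{n^4}\log
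\lambda_n^{\otimes N}\bigl\{A\in\cH_{n,R}^N:\mu_A\in O\bigr\},
$$
where $O$ runs over the open neighborhoods of $\mu$. The {\it lower entropy}
$\underline\chi_R(\mu)$ is defined in the same way with liminf.
\end{definition}

The pressures are finite by \eqref{F-2.1}. When $N_2=0$, the upper quantities
are, up to an additive constant, the free pressure of \cite{Hi} and the free
entropy of \cite{V1} computed along the sizes $n^2$. The first part of the
next proposition is proved as in \cite[Theorem 4.5]{Hi}, and the second is the
compactness step in Varadhan's lemma \cite[\S4.3]{DZ}.

\begin{prop}\label{P-2.2}
Let $h$ be a selfadjoint polynomial.
\begin{itemize}
\item[(1)] For every $\mu\in\cT_R$,
$$
\underline\pi_R(h)\ge-\mu(h)+\underline\chi_R(\mu),\qquad
\overline\pi_R(h)\ge-\mu(h)+\overline\chi_R(\mu).
$$
\item[(2)] There is a $\mu\in\cT_R$ with
$\overline\pi_R(h)=-\mu(h)+\overline\chi_R(\mu)$.
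\end{itemize}
\end{prop}

\begin{proof}
(1) Restrict the integral to those $A$ with $\mu_A(h)<\mu(h)+\delta$, and let
$\delta\to0$.

(2) Suppose that $-\mu(h)+\overline\chi_R(\mu)<\overline\pi_R(h)$ for every
$\mu$. Then each $\mu$ has an open neighborhood $O$ such that the part of the
integral over $\{\mu_A\in O\}$ has upper exponential rate smaller than
$\overline\pi_R(h)$. Finitely many of these neighborhoods cover $\cT_R$, which
contradicts the definition of $\overline\pi_R(h)$.
\end{proof}

The following shows that a difference between the upper and lower quantities
cannot come from an absence of microstates in some dimensions.

\begin{prop}\label{P-2.3}
If an open set $O\subset\cT_R$ contains $\mu_A$ for some
$A\in\cH_{m,R}^N$, then for every large $n$ it contains $\mu_B$ for some
$B\in\cH_{n,R}^N$.
\end{prop}

\begin{proof}
Identify $V:=\bC^m\otimes\bC^{\lfloor n/m\rfloor}$ with a subspace of $\bC^n$.
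Let $B_i$ act on $V\otimes V$ as $A_i$ tensored with the identity, and as zero
on the orthogonal complement. The subspace $V^{\otimes3}$ reduces $\widehat B$,
the restriction of $\widehat B$ to it has distribution $\mu_A$, and its
relative dimension tends to $1$. Hence $\mu_B\to\mu_A$.
\end{proof}

\section{Approximate solutions of the pentagon equation}

When $n=2^j$, index a basis of $\bC^n$ by $(\bZ/2\bZ)^j$ and define
\begin{equation}\label{F-3.1}
W^\circ(e_x\otimes e_y):=e_x\otimes e_{x+y}.
\end{equation}
This is a symmetry. One checks on basis vectors that $(W^\circ F)^3=1$ and
that $W^\circ$ satisfies the pentagon equation
\begin{equation}\label{F-3.2}
W_{23}W_{12}=W_{12}W_{13}W_{23}.
\end{equation}
Baaj and Skandalis \cite{BS} reconstruct a group from an exact commutative
solution of \eqref{F-3.2}. We need a version of this that tolerates small
errors, uniformly in the dimension.

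\begin{thm}\label{T-3.1}
Let $n_k\to\infty$ and let $W^{(k)}\in M_{n_k}\otimes M_{n_k}$ be symmetries
such that
$$
\bigl\|W^{(k)}_{23}W^{(k)}_{12}-W^{(k)}_{12}W^{(k)}_{13}W^{(k)}_{23}\bigr\|_2
\to0,\qquad
\min_\pm\bigl\|(W^{(k)}F)^3\pm1\bigr\|_2\to0.
$$
Then $\dist(\log_2n_k,\bZ)\to0$.
\end{thm}

It suffices to prove the convergence along an arbitrary free ultrafilter
$\omega$, and limits in this section are taken along $\omega$. Put
$\cM^{(p)}:=\prod_\omega M_{n_k}^{\otimes p}$ and $\cM:=\cM^{(1)}$. The leg
embeddings and the partial traces pass to these ultraproducts. The symmetry
$W:=(W^{(k)})\in\cM^{(2)}$ satisfies \eqref{F-3.2} exactly, and
$(WF)^3=\pm1$. We may rewrite \eqref{F-3.2} in either of the forms
\begin{equation}\label{F-3.3}
W_{12}W_{13}=W_{23}W_{12}W_{23},\qquad W_{13}W_{23}=W_{12}W_{23}W_{12}.
\end{equation}
The first shows that $W_{12}W_{13}$ is selfadjoint, so $W_{12}$ and $W_{13}$
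commute. Define
$$
\Phi_k(a):=(\id\otimes\tr)\bigl(W^{(k)}(a\otimes1)W^{(k)}\bigr),
\qquad a\in M_{n_k},
$$
let $\Phi$ be the induced map on $\cM$, and set
$\cZ:=\{a\in\cM:[W,a\otimes1]=0\}$.

\begin{lemma}\label{L-3.2}
The map $\Phi$ is the trace-preserving conditional expectation onto $\cZ$.
Moreover, $\cZ\otimes1=\prod_\omega B_k$ for some unital $*$-subalgebras
$B_k\subset M_{n_k}\otimes M_{n_k}$.
\end{lemma}

\begin{proof}
Since $W=W^*$, the map $\Phi$ is symmetric for the trace inner product. Place
$a\in\cM$ on the first of three legs. By \eqref{F-3.3},
$$
\Phi^2(a)=E_1(W_{12}W_{13}\,a\,W_{13}W_{12})
=E_1(W_{23}W_{12}\,a\,W_{12}W_{23})=\Phi(a),
$$
because $W_{23}$ commutes with $a$ and conjugation by $W_{23}$ does not affect
$E_1$. Thus $\Phi$ is an orthogonal projection, and
\begin{equation}\label{F-3.4}
\|[W,a\otimes1]\|_2^2=2\|a\|_2^2-2\langle\Phi(a),a\rangle
=2\|a-\Phi(a)\|_2^2 .
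\end{equation}
Hence its range is $\cZ$.

Let $u_1,\dots,u_p\in\cM$ be represented by the unitaries in (II). For
$x\in\cM^{(2)}$ put $a:=(\id\otimes\tr)(x)$. The inequality in (II) compares
quadratic forms, so it survives tensoring with a Hilbert space and gives
$$
\kappa_0\|x-a\otimes1\|_2^2\le\sum_i\|[1\otimes u_i,x]\|_2^2.
$$
By \eqref{F-3.4} we also have
$$
\sqrt2\,\|a-\Phi(a)\|_2\le\|[W,x]\|_2+2\|x-a\otimes1\|_2 .
$$
Therefore the unitaries $W,1\otimes u_1,\dots,1\otimes u_p$ have commutant
$\cZ\otimes1$ in $\cM^{(2)}$ and have spectral gap. Now apply (I).
\end{proof}

\begin{lemma}\label{L-3.3}
There are matrix units $e_{xy}$ and symmetries $U_x$ in $M_{n_k}$,
$1\le x,y\le n_k$, such that $W$ is represented by the sequence
$\sum_xe_{xx}\otimes U_x$.
\end{lemma}

\begin{proof}
Choose a maximal abelian $*$-subalgebra $C_k$ of $B_k$, with minimal
projections $q_i$, and put $a_i:=(\id\otimes\tr)(q_i)$. The number
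$$
\delta_k:=\sum_i\|q_i-a_i\otimes1\|_2^2=1-\sum_i\tr(a_i^2)
$$
is the average of $\|z-E_1(z)\|_2^2$ over the symmetries $z=\sum_i\pm q_i$.
Every sequence of such symmetries represents an element of $\cZ\otimes1$, so
$\delta_k\to0$. By (III) there are projections $p_i\in M_{n_k}$ with sum $1$
such that $\sum_i\|q_i-p_i\otimes1\|_2^2\to0$. Let $D_k$ be their linear span
and $\cD:=\prod_\omega D_k$. The contraction $v_k:=\sum_iq_i(p_i\otimes1)$
satisfies
$$
q_iv_k=v_k(p_i\otimes1),\qquad
\tr(v_k)=1-\frac12\sum_i\|q_i-p_i\otimes1\|_2^2\to1.
$$
Thus $(v_k)$ represents $1$, and $\prod_\omega C_k=\cD\otimes1$. By (V), $\cD$
is maximal abelian in $\cZ$.

Let $\Psi_k(a):=\sum_ip_iap_i$, and let $\Psi$ be the induced map on $\cM$.
For $a\in\cM$, the element $\Phi\Psi(a)$ lies in $\cZ$ and commutes with
$\cD$, so it lies in $\cD$. It has the same inner products with elements of
$\cD$ as $a$ does. Hence $\Phi\Psi=E_\cD$. Since this holds for every bounded
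sequence, the norms of the maps
$$
\Theta_k:=\Phi_k\Psi_k-E_{D_k}:(M_{n_k},\|\cdot\|)\to(M_{n_k},\|\cdot\|_2)
$$
tend to $0$. Write $W^{(k)}=\sum_\alpha w_\alpha\otimes b_\alpha$ with
$(b_\alpha)$ an orthonormal basis of $M_{n_k}$. Unitarity gives
$\sum_\alpha w_\alpha^*w_\alpha=\sum_\alpha w_\alpha w_\alpha^*=1$, so by (IV)
\begin{equation}\label{F-3.5}
\|(\Theta_k\otimes\id)(W^{(k)})\|_2^2=\sum_\alpha\|\Theta_k(w_\alpha)\|_2^2
\le2\|\Theta_k\|^2\to0.
\end{equation}

The maps $\Psi_k\otimes\id$ and $\Phi_k\otimes\id$ are contractive for both
norms, so they induce maps on $\cM^{(2)}$. The first of these fixes $W$ by
(V), because $W$ commutes with $\cD\otimes1$. The second fixes $W$ because
$E_{12}(W_{13}W_{12}W_{13})=W_{12}$. By \eqref{F-3.5}, $W$ is therefore
represented by the selfadjoint contractions
$(E_{D_k}\otimes\id)(W^{(k)})\in D_k\otimes M_{n_k}$. By \eqref{F-1.1} it is
also represented by their signs. It remains to choose an orthonormal basis of
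$\bC^{n_k}$ in which $D_k$ is diagonal.
\end{proof}

The next lemma is a majority argument of the kind used in linearity testing
\cite{BLR}. See \cite{GL} for approximate multiplication tables in metric
groups.

\begin{lemma}\label{L-3.4}
Let $\cU$ be a set of $m\ge1$ elements of a group with a bi-invariant metric
$d$, such that $u^2=1$ for all $u\in\cU$ and $d(u,v)\ge1$ for distinct
$u,v\in\cU$. Let $0<\theta\le1/100$, and assume that $d(uv,\cU)\le\theta$ for
all but at most $\theta^2m^2$ pairs $(u,v)\in\cU^2$. Then for some integer
$j$,
$$
(1-\theta)m\le2^j\le\frac m{1-4\theta}.
$$
\end{lemma}

\begin{proof}
For $t\le6$, call a group element $g$ {\it $t$-good} if $d(gv,\cU)\le t\theta$
for all but at most $t\theta m$ elements $v\in\cU$. For such $v$ the point of
$\cU$ nearest to $gv$ is unique, and it depends injectively on $v$.
Consequently the product of an $s$-good and a $t$-good element is
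$(s+t)$-good when $s+t\le6$. The set $\cU_0$ of $1$-good elements of $\cU$ has
at least $(1-\theta)m$ elements. By injectivity again, if $g$ is $t$-good then
\begin{equation}\label{F-3.6}
\#\bigl\{(u,v)\in\cU_0^2:d(g,uv)\le t\theta\bigr\}\ge(1-(t+2)\theta)m.
\end{equation}

If $g$ and $h$ are $6$-good, choose $v\in\cU$ such that both $gv$ and $hv$ are
within $12\theta/2$ of $\cU$. Since $d(g,h)=d(gv,hv)$, either
$d(g,h)\le12\theta$ or $d(g,h)\ge1-12\theta$. As $24\theta<1-12\theta$, the
first alternative is an equivalence relation on the $6$-good elements. Let $G$
be the set of its classes. By \eqref{F-3.6}, each class contains a product of
two elements of $\cU_0$, and such a product is $2$-good.

For $2$-good $g,h$ define $[g][h]:=[gh]$. Changing the representatives moves
$gh$ by at most $24\theta$, so this is well defined. For $2$-good $g,h,l$, both
$([g][h])[l]$ and $[g]([h][l])$ equal $[ghl]$. The class $[1]$ is a unit, and
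$[vu]$ is inverse to $[uv]$ for $u,v\in\cU_0$. Thus $G$ is a group. By
\eqref{F-3.6} with $t=2$ we have $|G|(1-4\theta)m\le m^2$. Distinct elements
of $\cU_0$ lie in distinct classes, and these classes belong to
$J:=\{g\in G:g^2=1\}$. Hence
$$
(1-\theta)m\le|J|\le|G|\le\frac m{1-4\theta},
$$
and in particular $|J|>\frac34|G|$.

For $g\in J$, the set $J\cap gJ$ has more than $|G|/2$ elements, all of which
commute with $g$. So $g$ is central. Therefore $J$ is a subgroup, $J=G$, and
$|G|$ is a power of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-3.1}]
By Lemma \ref{L-3.3} we may assume $W^{(k)}=\sum_xe_{xx}\otimes U_x$. This
does not change $\Phi$ or $\cZ$. Let $\Delta_k$ be the diagonal subalgebra of
$M_{n_k}$. Then $\prod_\omega\Delta_k\subset\cZ$, and we claim that equality
holds.

Put $W':=FWF$. The relation $(WF)^3=\pm1$ says that $F=\pm WW'W$. For
$z\in\cZ$ we get
$$
1\otimes z=F(z\otimes1)F=WW'(z\otimes1)W'W,
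$$
that is,
$$
W(1\otimes z)W=W'(z\otimes1)W'.
$$
The left side belongs to $\prod_\omega(\Delta_k\otimes M_{n_k})$ and the right
side to $\prod_\omega(M_{n_k}\otimes\Delta_k)$. Applying the two conditional
expectations in turn, we see that both belong to the abelian algebra
$\prod_\omega(\Delta_k\otimes\Delta_k)$. Since $z\mapsto W(1\otimes z)W$ is an
injective homomorphism, $\cZ$ is abelian. The claim follows because
$\prod_\omega\Delta_k$ is maximal abelian in $\cM$.

Call two distinct indices $x,y$ {\it close} if $\|U_x-U_y\|_2<1$, or
equivalently $\tr(U_xU_y)>1/2$. Choose a maximal family of disjoint close
pairs $(x,y)$, say $s_k$ of them, and let $a_k$ be the sum of the
corresponding $e_{xy}$. This is a contraction with zero diagonal, so
$\|\Phi_k(a_k)\|_2\to0$ by the claim and Lemma \ref{L-3.2}. On the other hand
$\Phi_k(e_{xy})=\tr(U_xU_y)e_{xy}$, whence
$\|\Phi_k(a_k)\|_2^2\ge s_k/(4n_k)$. Thus the set $I_k$ of unpaired indices
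satisfies $|I_k|/n_k\to1$. By maximality, the symmetries $U_x$, $x\in I_k$,
are at mutual distance at least $1$.

Next, we have
\begin{align*}
W^{(k)}_{13}W^{(k)}_{23}&=\sum_{x,y}e_{xx}\otimes e_{yy}\otimes U_xU_y,\\
W^{(k)}_{12}W^{(k)}_{23}W^{(k)}_{12}
&=\sum_{x,z}e_{xx}\otimes U_xe_{zz}U_x\otimes U_z .
\end{align*}
By \eqref{F-3.3}, the squared distance between these two unitaries tends to
zero. Computing it from their inner product, we obtain
$$
\sum_{x,y,z}\frac{|(U_x)_{yz}|^2}{n_k^2}\,\|U_xU_y-U_z\|_2^2\to0.
$$
The coefficients form a probability distribution on triples, under which the
pair $(x,y)$ is uniformly distributed and so is $z$. Fix
$0<\theta\le1/100$. With probability tending to $1$ we have $z\in I_k$ and
$\|U_xU_y-U_z\|_2\le\theta$. Hence, for $\omega$-almost all $k$, Lemma
\ref{L-3.4} applies to $\{U_x:x\in I_k\}$ in $(U(n_k),\|\cdot\|_2)$. Since
$|I_k|/n_k\to1$ and $\theta$ is arbitrary, the theorem follows.
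\end{proof}

\section{Recognition of the flip}

For $S,T\in\cH_n$ put $\sigma:=S_{12}T_{23}$ and
\begin{equation}\label{F-4.1}
\rho(S,T):=\int_{U(n^2)}
\bigl\|(\id-E_{23})\bigl(\sigma(U\otimes1)\sigma^*\bigr)\bigr\|_2^2\,dU.
\end{equation}
If $S=T=F$, then $\sigma(X\otimes1)\sigma^*=1\otimes X$ for all
$X\in M_n\otimes M_n$, and so $\rho(S,T)=0$. The following is an approximate
converse. Its proof uses the operator Schmidt decomposition, as in \cite{Za}.

\begin{lemma}\label{L-4.1}
Let $S,T\in\cH_{n_k}$ be symmetries depending on $k$, with $\rho(S,T)\to0$.
Then there are unitaries $u,u'\in M_{n_k}$ and signs $\eps,\eps'$, also
depending on $k$, such that
$$
\|S-\eps(u^*\otimes1)F(u\otimes1)\|_2\to0,\qquad
\|T-\eps'(1\otimes u')F(1\otimes u'^*)\|_2\to0.
$$
\end{lemma}

\begin{proof}
Write $n=n_k$ and $\rho=\rho(S,T)$. The expectation $E_{23}$ is the average of
the conjugations by unitaries on the first leg, and $E_3$ is the average of
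the conjugations by unitaries on the first two legs. As $\sigma$ is unitary,
Fubini's theorem and the trace property give
$$
1-\rho=\int_{U(n^2)}\|E_{23}(\sigma(U\otimes1)\sigma^*)\|_2^2\,dU
=\int_{U(n)}\|E_3(\sigma^*(v\otimes1\otimes1)\sigma)\|_2^2\,dv.
$$
Define $\alpha_S(v):=(\tr\otimes\id)(S(v\otimes1)S)$, and $\alpha_T$ likewise.
Tracing out the first leg and then the second, we see that the last integrand
is $\|\alpha_T\alpha_S(v)\|_2^2$. Both maps are contractions for
$\|\cdot\|_2$, so \eqref{F-1.2} yields
$$
n^{-2}\|\alpha_S\|_{\rm HS}^2\ge1-\rho,\qquad
n^{-2}\|\alpha_T\|_{\rm HS}^2\ge1-\rho.
$$

Write $FS=\sum_i\sqrt{\nu_i}\,a_i\otimes b_i$ with orthonormal families
$(a_i)$ and $(b_i)$, where $\nu_1\ge\nu_2\ge\cdots\ge0$ and $\sum_i\nu_i=1$.
Then
$$
\alpha_S(v)=(\id\otimes\tr)\bigl(FS(v\otimes1)SF\bigr)=\sum_i\nu_ia_iva_i^*,
$$
and hence $n^{-2}\|\alpha_S\|_{\rm HS}^2=\sum_i\nu_i^2\le\nu_1$. It follows
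that $\|FS-a_1\otimes b_1\|_2^2=2-2\sqrt{\nu_1}\le2\rho$. Let $u,v$ be the
unitary factors in polar decompositions of $a_1,b_1$. Then $u\otimes v$ is a
unitary nearest to $a_1\otimes b_1$ in $\|\cdot\|_2$, so that
$$
\|S-F(u\otimes v)\|_2\le2\sqrt{2\rho}.
$$
Since $S^2=1$ and $(F(u\otimes v))^2=vu\otimes uv$, we get $\tr(uv)^2\to1$.
Hence $\|v-\eps u^*\|_2\to0$ for suitable signs $\eps$. Finally,
$$
F(u\otimes u^*)=(u^*\otimes1)F(u\otimes1)=(1\otimes u)F(1\otimes u^*).
$$
We use the first expression for $S$. The same argument, with the second
expression, applies to $T$.
\end{proof}

Now let $s,w$ be left variables and $t$ a right variable. Put $w':=twt$ and
$w'':=sw's$, write $|p|^2:=p^*p$, and define
$$
q_0:=|s^2-1|^2+|t^2-1|^2+|w^2-1|^2+|(ws)^3-1|^2+|w''w-ww'w''|^2.
$$
For $S,T,W\in\cH_n$, let $Q_0(S,T,W)$ be the normalized trace of $q_0$
evaluated at $s=S_{12}$, $t=T_{23}$, $w=W_{12}$. When $S,T\in\{F,-F\}$, the
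values of $w'$ and $w''$ are $W_{13}$ and $W_{23}$. In particular
$Q_0(F,F,W^\circ)=0$ when $n$ is a power of $2$. Set
$$
\cN:=\{n\in\bN:\dist(\log_2n,\bZ)\ge1/4\}.
$$
This set contains all the numbers $3\cdot2^j$.

\begin{prop}\label{P-4.2}
There is a constant $c>0$ such that, for all large $n\in\cN$,
$$
Q_0(S,T,W)+\rho(S,T)\ge c\quad\mbox{for all $S,T,W\in\cH_{n,3}$}.
$$
\end{prop}

\begin{proof}
Otherwise there are $n_k\to\infty$ in $\cN$ and $S,T,W\in\cH_{n_k,3}$ for
which both terms tend to $0$. On operator norm balls, $Q_0$ and $\rho$ are
Lipschitz for $\|\cdot\|_2$ with constants independent of $n$. By
\eqref{F-1.1} we may thus assume that $S,T,W$ are symmetries. Take $u,u'$ as
in Lemma \ref{L-4.1} and conjugate $S_{12},T_{23},W_{12}$ by
$u\otimes1\otimes u'^*$. This preserves $Q_0$ and the legs on which each
matrix acts. Afterwards $S$ and $T$ are, up to signs, asymptotically equal to
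$F$. The new $W$ therefore satisfies the assumptions of Theorem \ref{T-3.1},
which contradicts $n_k\in\cN$.
\end{proof}

\section{Oscillation of free pressure and entropy}

With $c$ as in Proposition \ref{P-4.2}, fix an integer $r\ge4\cdot3^8/c$. Add
left variables $x_1,\dots,x_r$ and right variables $y_1,\dots,y_r$ to $s,t,w$,
so that $N=2r+3$, and define
\begin{equation}\label{F-5.1}
q:=q_0+\sum_{i=1}^r|st\,x_i\,ts-y_i|^2 .
\end{equation}
For any $s,t$ the new relations have the solution $x_i=y_i=0$. Their role is
that they have a large volume of approximate solutions only when $\rho$ is
small.

\begin{thm}\label{T-5.1}
There is a constant $K$ such that the following hold for all large $\beta$.
\begin{itemize}
\item[(1)] If $n$ is a large power of $2$, then
$$
P_{3,n}\Bigl(\frac\beta2q\Bigr)\ge P_{3/2,n}\Bigl(\frac\beta2q\Bigr)
\ge-\frac{r+3}2\log\beta-K.
$$
\item[(2)] If $n\in\cN$ is large, then
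$$
P_{3,n}\Bigl(\frac\beta2q\Bigr)\le-\frac{r+4}2\log\beta+K.
$$
\end{itemize}
Hence
$\overline\pi_3(\beta q/2)-\underline\pi_3(\beta q/2)\ge\frac12\log\beta-2K$,
and the free pressure of $\beta q/2$ does not converge when $\beta$ is large.
\end{thm}

\begin{proof}
(1) The first inequality is clear. Let $\beta\ge1$ and
$\delta:=\frac12\beta^{-1/2}$. Consider the tuples satisfying
$$
\|S-F\|,\ \|T-F\|,\ \|W-W^\circ\|\le\delta,\qquad
\|X_i\|\le1,\qquad\|Y_i-X_i\|\le\delta .
$$
They lie in $\cH_{n,3/2}^N$. By \eqref{F-2.1} and Fubini's theorem, their
volume is at least $(4^{-N}\delta^{r+3})^{n^4}$. Each of the $r+5$ polynomials
whose squared moduli add up to $q$ vanishes at $S=T=F$, $W=W^\circ$,
$Y_i=X_i$. On the above set each therefore has operator norm at most
$K_0\delta$, with an absolute constant $K_0$. Consequently
$$
P_{3/2,n}\Bigl(\frac\beta2q\Bigr)
\ge(r+3)\log\delta-N\log4-\frac{(r+5)K_0^2}8 .
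$$

(2) Fix $S,T,W\in\cH_{n,3}$ and put $\sigma:=S_{12}T_{23}$. Define a positive
operator $L$ on $\cH_n$ by
$$
\langle LX,X\rangle:=
\bigl\|(\id-E_{23})\bigl(\sigma(X\otimes1)\sigma^*\bigr)\bigr\|_2^2 .
$$
Since $\|\sigma\|\le9$, we have $0\le L\le3^8$. An orthonormal basis of
$\cH_n$ is also a complex orthonormal basis of $M_n\otimes M_n$. So by
\eqref{F-1.2} and \eqref{F-4.1}, the average of the eigenvalues of $L$ is
$\rho:=\rho(S,T)$. Concavity of the logarithm gives
$\log(1+\beta\xi)\ge3^{-8}\xi\log\beta$ for $0\le\xi\le3^8$, and hence
\begin{equation}\label{F-5.2}
\frac1{n^4}\log\det(1+\beta L)\ge3^{-8}\rho\log\beta .
\end{equation}

For $X\in\cH_n$ write $E_{23}(\sigma(X\otimes1)\sigma^*)=1\otimes X'$ with
$X'\in\cH_n$. Then
$$
\|\sigma(X\otimes1)\sigma^*-1\otimes Y\|_2^2
=\langle LX,X\rangle+\|X'-Y\|_2^2 .
$$
On $\cH_{n,3}$ we have $1\le\exp\bigl(\frac12n^4(9-\|X\|_2^2)\bigr)$.
Inserting this factor and then integrating over all of $\cH_n$, first in $Y$
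and then in $X$, we get
\begin{align*}
&\int_{\cH_{n,3}^2}\exp\Bigl(-\frac\beta2n^4
\|\sigma(X\otimes1)\sigma^*-1\otimes Y\|_2^2\Bigr)
\,d\lambda_n(X)\,d\lambda_n(Y)\\
&\qquad\le e^{9n^4/2}\,\beta^{-n^4/2}\det(1+\beta L)^{-1/2}.
\end{align*}
Apply this to each of the $r$ pairs $(X_i,Y_i)$, and use \eqref{F-5.2} and the
upper bound in \eqref{F-2.1} for the three remaining variables. This gives
$$
P_{3,n}\Bigl(\frac\beta2q\Bigr)\le\frac{9(r+3)}2-\frac r2\log\beta
-\frac12\inf_{S,T,W\in\cH_{n,3}}
\bigl(\beta Q_0+3^{-8}r\rho\log\beta\bigr).
$$
If $\beta\ge1$ and $c\beta\ge4\log\beta$, then by the choice of $r$ and
Proposition \ref{P-4.2},
$$
\beta Q_0+3^{-8}r\rho\log\beta\ge\frac4c(Q_0+\rho)\log\beta\ge4\log\beta
$$
for all large $n\in\cN$. This proves (2).
\end{proof}

\begin{cor}\label{C-5.2}
For every $R>0$ and $M>0$ there is a $\mu\in\cT_R$ such that
$\overline\chi_R(\mu)$ is finite and
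$$
\underline\chi_R(\mu)\le\overline\chi_R(\mu)-M.
$$
Every neighborhood of this $\mu$ has microstates in all large dimensions.
\end{cor}

\begin{proof}
Rescaling the variables shifts both entropies by the same constant, so we may
take $R=3$. Let $h:=\beta q/2$ with $\beta$ large, and choose $\mu$ as in
Proposition \ref{P-2.2}\,(2). Then
$\overline\chi_3(\mu)=\mu(h)+\overline\pi_3(h)$ is finite, while
$\underline\chi_3(\mu)\le\mu(h)+\underline\pi_3(h)$. The inequality now
follows from Theorem \ref{T-5.1}, and the last assertion from Proposition
\ref{P-2.3}.
\end{proof}

\section{Large deviations of Gaussian ensembles}

Random elements $\xi_n$ of a topological space satisfy a {\it large deviation
principle} at speed $n^4$ if there is a lower semicontinuous function $I\ge0$
such that, for every Borel set $B$,
$$
-\inf_{B^\circ}I\le\liminf_{n\to\infty}\frac1{n^4}\log\mathbb P(\xi_n\in B)
\le\limsup_{n\to\infty}\frac1{n^4}\log\mathbb P(\xi_n\in B)
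\le-\inf_{\overline B}I.
$$
In that case, by Varadhan's lemma \cite[\S4.3]{DZ}, the limit
\begin{equation}\label{F-6.1}
\lim_{n\to\infty}\frac1{n^4}\log\mathbb E\exp\bigl(-n^4f(\xi_n)\bigr)
\end{equation}
exists for every bounded continuous real function $f$. (Compact level sets of
$I$ are not needed here, as the range of $f$ can be cut into finitely many
short closed intervals.)

To remove the norm cutoff we compress the tails of the spectrum, a device used
for free entropy by Belinschi and Bercovici \cite{BB}. Define an increasing
$C^1$ diffeomorphism $\phi:\bR\to(-3,3)$ by
$$
\phi(t):=\begin{cases}t&\text{if $|t|\le2$},\\[2pt]
\mathrm{sgn}(t)\bigl(3-(|t|-1)^{-1}\bigr)&\text{if $|t|\ge2$}.\end{cases}
$$

\begin{lemma}\label{L-6.1}
For every nonnegative Borel function $f$ on $\cH_n$,
$$
\int_{\cH_n}f(\phi(A))\exp\bigl(-\tfrac14n^4\|A\|_2^2\bigr)\,d\lambda_n(A)
\le\int_{\cH_{n,3}}f\,d\lambda_n .
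$$
\end{lemma}

\begin{proof}
The map $A\mapsto\phi(A)$ is injective. Its Jacobian is
$\prod_{i,j}\phi^{[1]}(t_i,t_j)$, where $t_1,\dots,t_{n^2}$ are the
eigenvalues of $A$ and $\phi^{[1]}$ is the divided difference of $\phi$. Put
$\psi(t):=(1+(|t|-2)_+)^{-1}$. If $s,t\ge2$ or $s,t\le-2$, then
$\phi^{[1]}(s,t)=\psi(s)\psi(t)$. In all other cases, cutting the interval
between $s$ and $t$ at $\pm2$ expresses $\phi^{[1]}(s,t)$ as a convex
combination of $1$, $\psi(s)$ and $\psi(t)$. Thus
$\phi^{[1]}(s,t)\ge\psi(s)\psi(t)$ always, and the Jacobian is at least
$\exp(2n^4\tr(\log\psi(A)))$. Since
$-2\log\psi(t)\le2(|t|-2)_+\le t^2/4$, the result follows by changing
variables.
\end{proof}

Let $G=(G_1,\dots,G_N)$ be independent GUE matrices on $\bC^n\otimes\bC^n$,
with $N_1=r+2$ and $N_2=r+1$ as in Section 5.

\begin{thm}\label{T-6.2}
There are $m\in\bN$ and selfadjoint $a_0,a_1,\dots,a_N\in M_m$, independent of
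$n$, such that the empirical eigenvalue distribution of the Gaussian matrix
$$
H_n:=a_0\otimes1+\sum_{i\le N_1}a_i\otimes(G_i\otimes1)
+\sum_{i>N_1}a_i\otimes(1\otimes G_i)\ \in\ M_m\otimes M_n^{\otimes3}
$$
satisfies no large deviation principle at speed $n^4$ in the weak topology.
\end{thm}

\begin{proof}
By a {\it pencil} of size $l$ we mean an expression
$\Lambda(A)=b_0\otimes1+\sum_ib_i\otimes\widehat A_i$ with selfadjoint
$b_i\in M_l$ independent of $n$. We first express $\mu_A(q)$ through the
spectra of finitely many pencils.

Choose $l\ge3$ at least equal to the degree of $q$. Write each monomial of $q$
as $\zeta z_1\cdots z_l$, where $\zeta\in\bC$ and each $z_\nu$ is a variable
or $1$. Using matrix units of $M_l$, set
$$
V_\pm:=\pm\zeta e_{12}\otimes z_1+e_{23}\otimes z_2+\dots+e_{l1}\otimes z_l,
\qquad\Lambda_\pm:=V_\pm+V_\pm^*.
$$
Expand $\tr(\Lambda_\pm^l)$ over closed walks of length $l$ on the $l$-cycle.
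A walk that does not go around the cycle crosses the first edge an even number
of times, so its contribution does not depend on the sign. Hence
$$
\tr(\Lambda_+^l)-\tr(\Lambda_-^l)
=4\,\mathrm{Re}\bigl(\zeta\,\tr(z_1\cdots z_l)\bigr).
$$
Sum over the monomials, and cut off the functions $\pm t^l/4$ outside a large
interval. We obtain pencils $\Lambda_j$ of size $l$ and compactly supported
real $C^1$ functions $f_j$ such that
$$
\sum_j\tr\bigl(f_j(\Lambda_j(A))\bigr)=\mu_A(q)
\quad\mbox{for all $n$ and all $A\in\cH_{n,3}^N$}.
$$

Let $g:\bR\to[0,1]$ be continuous, equal to $0$ on $[-3/2,3/2]$ and to $1$
outside $(-2,2)$. For arbitrary $A\in\cH_n^N$ write
$\phi(A):=(\phi(A_1),\dots,\phi(A_N))$. The normalized rank of
$\Lambda_j(A)-\Lambda_j(\phi(A))$ is at most $\sum_i\tr(g(A_i))$. By eigenvalue
interlacing, a selfadjoint perturbation of normalized rank $\delta$ changes
$\tr(f_j(\cdot))$ by at most $\delta\|f_j'\|_{L^1}$. With
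$K_1:=\sum_j\|f_j'\|_{L^1}$, the function
$$
Q(A):=\sum_j\tr\bigl(f_j(\Lambda_j(A))\bigr)+K_1\sum_i\tr(g(A_i))
$$
therefore satisfies
\begin{equation}\label{F-6.2}
Q(A)\ge\mu_{\phi(A)}(q)\ \mbox{ on $\cH_n^N$},\qquad
Q(A)=\mu_A(q)\ \mbox{ on $\cH_{n,3/2}^N$}.
\end{equation}
Add the pencils $1\otimes\widehat A_i$ of size $l$, with the functions
$K_1(g-1)$, to our list. Then
$$
Q(A)=NK_1+\sum_{j=1}^p\tr\bigl(f_j(\Lambda_j(A))\bigr),
$$
where all the $f_j$ are continuous and supported in one interval $[-b,b]$.

Fix $\beta$ so large that Theorem \ref{T-5.1} applies and
\begin{equation}\label{F-6.3}
\tfrac12\log\beta>2K+2N+1.
\end{equation}
For $M\ge2b$ define
$$
\Lambda:=\bigoplus_{j=1}^p(\Lambda_j+jM),\qquad
f(t):=NK_1+p\sum_{j=1}^pf_j(t-jM).
$$
Only the eigenvalues of the $\Lambda_j(A)$ of modulus at least $M/2$
contribute to the difference $\tr(f(\Lambda(A)))-Q(A)$. By Chebyshev's
inequality, this difference is at most $K_2M^{-2}(1+\sum_i\|A_i\|_2^2)$ in
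modulus, with $K_2$ independent of $n$, $M$ and $A$. Fix $M$ so large that
\begin{equation}\label{F-6.4}
\frac\beta2\bigl|\tr(f(\Lambda(A)))-Q(A)\bigr|
\le\frac14\Bigl(1+\sum_i\|A_i\|_2^2\Bigr).
\end{equation}

Now put $H_n:=\Lambda(G)$, which has the required form, and
$$
J_n:=\frac1{n^4}\log\mathbb E\exp\Bigl(-\frac\beta2n^4\tr(f(H_n))\Bigr).
$$
By \eqref{F-6.4}, the inequality in \eqref{F-6.2}, and Lemma \ref{L-6.1}
applied in each variable,
$$
J_n\le\frac14+P_{3,n}\Bigl(\frac\beta2q\Bigr).
$$
On $\cH_{n,3/2}^N$ we have $\frac34\sum_i\|A_i\|_2^2\le2N$. Restricting the
expectation to this set, and using \eqref{F-6.4} and the equality in
\eqref{F-6.2}, we get
$$
J_n\ge-\frac14-2N+P_{3/2,n}\Bigl(\frac\beta2q\Bigr).
$$
Theorem \ref{T-5.1} and \eqref{F-6.3} now give
$$
\liminf_{j\to\infty}J_{2^j}\ge\frac12+\limsup_{\cN\ni n\to\infty}J_n.
$$
But $\tr(f(H_n))$ is a bounded and weakly continuous function of the empirical
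eigenvalue distribution of $H_n$. A large deviation principle would therefore
force $J_n$ to converge, by \eqref{F-6.1}.
\end{proof}

\begin{remark}\label{R-6.3}
Consider a tensor GUE model with one leg for each vertex of a finite simple
graph and sufficiently many GUE matrices on each edge. If two edges meet, the
model contains the one above, and so Theorem \ref{T-6.2} applies to it. Thus a
large deviation principle for all pencils is possible only when the edges are
pairwise disjoint, that is, when the model is a tensor product of ordinary GUE
families.
\end{remark}

The constant $c$, and hence the number $N$ of matrices, comes from a
compactness argument, and we do not know whether one left and one right matrix
suffice. We also note why the method stops short of ordinary GUE matrices.
Inside $M_n^{\otimes3}$ our matrices have only $O(n^4)$ degrees of freedom,
whereas Voiculescu's entropy of that algebra measures volumes on the scale
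$n^6$. The oscillation found here is invisible on that scale.

\end{document}
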